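\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{pretheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conditions}[theorem]{Conditions}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The ball is not the worst shape for packing\\ in dimensions 8 and 24}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a method for bounding the density of all packings by congruent copies of a nearly spherical body in dimensions 8 and 24. With it we construct centrally symmetric convex bodies, arbitrarily close to the ball, that cannot be packed as densely as balls. The analogue of Ulam's packing conjecture is therefore false in both dimensions.
\end{abstract}

\section{Introduction}

Let $\delta(K)$ be the greatest density of a packing of $\R^d$ by congruent copies of a convex body $K$, and let $B$ be the unit ball. A conjecture attributed to Ulam \cite{Gar95} states that $\delta(K)\ge\delta(B)$ for all convex bodies in $\R^3$. One can ask in any dimension whether the ball is the worst shape (see \cite[Problem 3]{Kal15} for the general minimization problem). In the plane it is not, as Reinhardt's smoothed octagon shows \cite{Rei34,FT50}. A proof that this shape is the worst centrally symmetric one has recently been announced \cite{Xue26}.

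The closest earlier results are due to Kallus. Combined with the Kepler conjecture \cite{Hal05}, his work shows that the three-dimensional ball is a local minimum of $\delta$ among centrally symmetric bodies \cite{Kal14}. He also proved a directional version without the symmetry assumption \cite{Kal15}. In dimensions 4 through 8 and 24, by contrast, he found centrally symmetric bodies near the ball whose \emph{lattice} packings are all worse than the best lattice packing of balls \cite{Kal14}.

Since then, Viazovska \cite{Via17} and Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV17} have proved that $\delta(B)=\pi^4/384$ for $d=8$ and $\delta(B)=\pi^{12}/12!$ for $d=24$. B\"or\"oczky, Radchenko and Ramos have obtained stability versions of these theorems \cite{BRR24}. These results do not remove the restriction to lattices. Even when the centers of a packing lie near a lattice, each body can be rotated independently of the others, and for a body at distance $\epsilon$ from the ball this changes the nonoverlap constraints by amounts of order $\epsilon$. That is at least as large as the loss one hopes to prove. Rotations can indeed help: in every dimension $d\ge3$, some ellipsoids pack more densely than in any lattice \cite{BK91}. To our knowledge, no convex body in any dimension $d\ge3$ has been shown to satisfy $\delta(K)<\delta(B)$.

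We adapt the technique by which Kallus and Kusner proved the local optimality of double lattice packings \cite{KK16}. They split the density into local problems, linearize the nonoverlap constraints, and certify the result with positive multipliers. When the natural local problem has the wrong optimum, as it does for the heptagon, they add an auxiliary objective: a combination of constraint functions that is negligible in the aggregate. Our local problem concerns one body and its neighbors, and it has the wrong optimum when the axis of the body points at a neighbor. We repair it with an auxiliary objective built from an explicit self-stress of the lattice. The functions of \cite{Via17,CKMRV17} then turn the linearized estimate into a bound for all packings.

\begin{pretheorem}
Let $(d,m)=(8,6)$ or $(24,10)$, and let
\[
K_\epsilon=\{x\in\R^d:\ |x|^2\le 1+\epsilon\,(x_1^m-10^{-5}x_1^{4000})\}.
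\]
There are $c,\epsilon_0>0$ such that for $0<\epsilon<\epsilon_0$ the set $K_\epsilon$ is a centrally symmetric convex body and
\[
\delta(K_\epsilon)\le\delta(B)-c\epsilon .
\]
In particular, in dimensions 8 and 24 the ball is not a local minimum of $\delta$, even among centrally symmetric bodies of revolution.
\end{pretheorem}

This follows from Theorem~\ref{thm:general}, which covers an infinite-dimensional family of perturbations. The loss has the largest possible order in $\epsilon$, but its coefficient is very small, and $\epsilon_0$ comes from a compactness argument. Ulam's original conjecture in dimension three is not affected.

\section{Theoretical Preparations}

\subsection{The two lattices}

Throughout, $(d,m)$ is $(8,6)$ or $(24,10)$, and $\Lambda$ is the $E_8$ lattice or the Leech lattice, of covolume 1. Its minimal length is $r=\sqrt2$ or $2$, and its set $\Delta$ of minimal vectors has $N=240$ or $196560$ elements. For a function $\varphi$ on $[-1,1]$, we write $\av{\varphi}$ for the mean of $\varphi(\theta_1)$ over unit vectors $\theta\in\R^d$. For even $p$,
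\begin{equation}\label{eq:moment}
\av{t^p}=\frac{1\cdot3\cdots(p-1)}{d(d+2)\cdots(d+p-2)} .
\end{equation}
We use the following standard facts \cite{CS99,DGS77}.

\begin{enumerate}
\item[(L1)] Up to isometry, $\Lambda$ is the only even unimodular lattice in $\R^d$ with no nonzero vector shorter than $r$. It is generated by $\Delta$. Its automorphism group is transitive on $\Delta$ and on ordered orthogonal pairs in $\Delta$.
\item[(L2)] There is an orthogonal basis $b_1,\dots,b_d$ of vectors of equal length such that $\Delta$ contains $D=\{\pm b_i\pm b_j:i\ne j\}$. For $d=8$, all angles between vectors of $\Delta$ are multiples of $60^\circ$ or $90^\circ$. For $d=24$, the coordinates of each vector of $\Delta\setminus D$ in this basis have the shape $\frac14(\pm2^8,0^{16})$ or $\frac14(\pm3,\pm1^{23})$.
\item[(L3)] The set $\Delta/r$ is a spherical $(m+1)$-design. In particular, for every unit vector $v$,
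\begin{equation}\label{eq:design}
\sum_{e\in\Delta}(v\cdot e/r)^m=N\av{t^m}.
\end{equation}
\item[(L4)] The number $M$ of lattice vectors of length at most $\sqrt3\,r$ is
\[
1+240+2160+6720=9121
\]
for $d=8$, and for $d=24$ it is
\[
1+196560+16773120+398034000+4629381120+34417656000<4\cdot10^{10}.
\]
\end{enumerate}

\subsection{Nearly optimal packings}

For a radial function $F$ we write $F(|x|)$ for $F(x)$.

\begin{theorem}[\cite{Via17,CKMRV17}]\label{thm:magic}
There is a radial Schwartz function $F\colon\R^d\to\R$ with $F(0)=\widehat F(0)=1$, $\widehat F\ge0$, and $F(\rho)\le0$ for $\rho\ge r$. If $\rho\ge r$ and $F(\rho)=0$, then $\rho^2$ is an even integer.
\end{theorem}

Poisson summation gives $\sum_{\lambda\in\Lambda}F(t\lambda)=t^{-d}\sum_{\lambda\in\Lambda}\widehat F(\lambda/t)$. At $t=1$ this forces $F$ and $\widehat F$ to vanish on $\Lambda\setminus\{0\}$. By the sign conditions, their derivatives vanish there too, except possibly that of $F$ at radius $r$. Differentiating at $t=1$, we recover the known identity (cf.\ \cite{CM16})
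\begin{equation}\label{eq:slope}
F'(r)=-\frac{d}{Nr}.
\end{equation}

Let $X\subset\R^d$ be a periodic set with $n$ points per period and $\nu$ points per unit volume. Sums over all points or all pairs of $X$ are taken modulo the period lattice, and pairs are unordered pairs of distinct points. Poisson summation and $\widehat F\ge0$ give the inequality of Cohn and Elkies \cite{CE03},
\begin{equation}\label{eq:CE}
\nu-1\le\frac2n\sum_{\{x,y\}}F(|x-y|).
\end{equation}

\begin{definition}
An $(R,\eta)$-\emph{chart} at $x\in X$ is an injection $\iota\colon\Lambda\cap RB\to X$ such that $\iota(0)=x$, the image contains every point of $X$ within distance $R-1$ of $x$, and for some orthogonal map $O$ we have $|\iota(\lambda)-x-O\lambda|\le\eta$ for all $\lambda\in\Lambda\cap RB$.
\end{definition}

We need only a qualitative form of stability. Its proof follows the uniqueness argument of \cite{CE03}.

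\begin{lemma}\label{lem:charts}
Let $X_j$ be periodic sets with minimum distance at least $r-o(1)$ and with $\nu_j\ge1-o(1)$. For fixed $R,\eta>0$, the proportion of points of $X_j$ that have an $(R,\eta)$-chart tends to $1$.
\end{lemma}

\begin{proof}
A positive term in \eqref{eq:CE} comes from a pair at distance between $r-o(1)$ and $r$. Such a term is $o(1)$, and each point lies in boundedly many such pairs. Hence $\nu_j\to1$ and
\begin{equation}\label{eq:absF}
\frac1{n_j}\sum_{\{x,y\}}\bigl|F(|x-y|)\bigr|\to0 .
\end{equation}

Translate $X_j$ by a uniformly random vector in a period cell. The sets with minimum distance at least $r/2$ form a compact metrizable space under local convergence. Let $X$ be any subsequential limit in distribution. Its law is translation invariant, its minimum distance is at least $r$, and its intensity (the expected number of points per unit volume) is $1$. For continuous $\chi\ge0$ of compact support, the sum of $\chi(x)\chi(y)|F(|x-y|)|$ over pairs is a continuous function on this space. Its expectation for $X$ is zero by \eqref{eq:absF}. So almost surely all squared distances in $X$ are even integers.

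By polarization, the group $L$ generated by $X-X$ is an even integral lattice. If $X$ is nonempty, then $\widetilde X=X+L$ is a single coset of $L$. Its density is $1/\operatorname{covol}L\le1$ when $L$ has full rank, and $0$ otherwise. The law of $\widetilde X$ is translation invariant, and by bounded convergence its intensity is the expectation of this density. But $\widetilde X$ contains $X$, which has intensity $1$. Thus $L$ is almost surely unimodular, and $\widetilde X\setminus X$ has intensity zero, so it is almost surely empty. By (L1), $X$ is almost surely congruent to $\Lambda$.

In any set close enough to a congruent copy of $\Lambda$, every point in the unit cube has an $(R,\eta)$-chart. The expected number of points without a chart in the unit cube therefore tends to zero, which is the assertion.
\end{proof}

\subsection{Self-stresses}

\begin{definition}
A \emph{bond} is a pair $\{x,y\}\subset\Lambda$ with $|x-y|=r$. A \emph{self-stress} is a finitely supported real function $\sigma$ on the bonds such that
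\[
\sum_y\sigma_{xy}(y-x)=0\qquad\text{for every }x\in\Lambda .
\]
A \emph{flex} of $W\subset\Lambda$ is a map $u\colon W\to\R^d$ with $(u(y)-u(x))\cdot(y-x)=0$ for all bonds in $W$. We call $W$ \emph{rigid} if every flex is trivial, that is, of the form $u(x)=\Omega x+u_0$ with $\Omega$ skew-symmetric.
\end{definition}

Self-stresses are a classical tool for packings \cite{Con88}. Arguments like the next one are used for kissing configurations in \cite{CJKT11}.

\begin{lemma}\label{lem:rigid}
Every finite subset of $\Lambda$ lies in a finite rigid set.
\end{lemma}

\begin{proof}
We first show that the star $\{0\}\cup\Delta$ is rigid. Let $u$ be a flex with $u(0)=0$, and put $\gamma(e,e')=u(e)\cdot e'+u(e')\cdot e$. The flex equations say that $u(e)\cdot e=0$, and that $\gamma$ vanishes on pairs at angle $60^\circ$. Clearly $\gamma(e,\pm e)=0$. If $e,e'$ are at angle $120^\circ$, then $e''=e+e'\in\Delta$ is at angle $60^\circ$ from both, and
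\[
\gamma(e,e')=u(e)\cdot e''+u(e')\cdot e''=-u(e'')\cdot(e+e')=0 .
\]
By (L1), an orthogonal pair may be taken to be $b_1\pm b_2$. For $j=2,3,4$ let
\[
U_j=\gamma(b_1+b_j,b_1-b_j)=\bigl(u(b_1+b_j)+u(b_1-b_j)\bigr)\cdot2b_1 .
\]
For $i\ne j$, summing $\gamma=0$ over the four pairs $(b_1\pm b_i,b_1\pm b_j)$ gives $U_i+U_j=0$. Hence $U_2=U_3=U_4=0$. So $\gamma$ vanishes whenever the angle is a multiple of $60^\circ$ or $90^\circ$.

If $\gamma$ vanishes on all pairs from a spanning set, then $u$ respects the linear relations in that set, and so agrees there with a skew-symmetric linear map. This settles $d=8$.

For $d=24$, it lets us assume that $u=0$ on $D$. For $e\in\Delta\setminus D$, the vector $u(e)$ is then orthogonal to $e$ and to each vector of $D$ at angle $60^\circ$, $90^\circ$ or $120^\circ$ from $e$. If $e$ has eight nonzero coordinates, these include all vectors of $D$ supported on those eight coordinates or on the other sixteen, and they span $\R^{24}$. Otherwise,change the signs of the $b_i$ so that $e=\frac14(-3,1^{23})$. The vectors in question then include $e$ and all $b_i-b_j$, which again span. Thus $u=0$.

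The stars centered at $0$ and at $b_1+b_2$ share the points $0$, $b_1\pm b_j$ and $b_2\pm b_j$ for $j\ge3$, which affinely span $\R^d$. A flex of their union is therefore trivial. By (L1), the same holds for any union of stars whose centers are connected by bonds, and every finite set lies in a finite such union.
\end{proof}

\begin{lemma}\label{lem:second}
Let $\sigma$ be a self-stress whose support lies in a finite rigid set $W$. There are $\eta,C>0$ with the following property. Suppose $\iota\colon W\to\R^d$ is within $\eta$ of an isometry, and $\bigl||\iota(x)-\iota(y)|-r\bigr|\le\zeta$ for every bond in $W$. Then
\[
\Bigl|\sum_{\{x,y\}}\sigma_{xy}\bigl(|\iota(x)-\iota(y)|-r\bigr)\Bigr|\le C\zeta^2 .
\]
\end{lemma}

\begin{proof}
We may assume that the isometry closest to $\iota$ in the least-squares sense is the identity. Then $u(x)=\iota(x)-x$ is orthogonal to the trivial flexes, and $\|u\|=O(\eta)$. For each bond,
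\[
|\iota(x)-\iota(y)|-r=\tfrac1r(u(y)-u(x))\cdot(y-x)+O(\|u\|^2).
\]
By rigidity, the linear terms define an injective map on the orthogonal complement of the trivial flexes. So $\|u\|=O(\zeta+\|u\|^2)$, and hence $\|u\|=O(\zeta)$ if $\eta$ is small. Summed against $\sigma$, the linear terms give $-\frac1r\sum_xu(x)\cdot\sum_y\sigma_{xy}(y-x)=0$.
\end{proof}

\subsection{Multipliers and auxiliary objectives}

Consider a body of revolution with radial function $1+\epsilon\varphi(\theta_1)$. If $\varphi(t)=t^m$, then by \eqref{eq:design} its mean radius in the $N$ contact directions is the same for every orientation. Giving all constraints the multiplier $1$ then shows that the density cannot rise to first order.

To make the density fall, we remove some volume near the two poles. For $\sqrt3/2<\tau<1$ and $0<\beta<\tau^m$, let
\[
\varphi_0(t)=t^m-\beta\,\mathbf 1_{\{|t|\ge\tau\}}\ \ge0 .
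\]
A body can now save room by pointing its poles at two neighbors, and equal multipliers no longer suffice. We will correct them around each such body with a self-stress of the following kind.

\begin{conditions}\label{cnd}
There are a vector $e\in\Delta$, a self-stress $\sigma$, and numbers $w,q>0$ as follows. Call a bond \emph{negative} if $\sigma<0$ on it.
\begin{enumerate}
\item $\sigma=1$ on the bonds $\{0,e\}$ and $\{0,-e\}$.
\item Every negative bond has $\sigma=-w$ and has both endpoints in $\sqrt3\,rB$.
\item At most $q$ points are endpoints of negative bonds, and no two negative bonds leave a point in opposite directions.
\item The number $\kappa=2(\tau^m-\beta)-\frac12wqN\av{t^m}$ satisfies $\kappa\ge2\beta wM$.
\end{enumerate}
\end{conditions}

\begin{theorem}\label{thm:criterion}
Assume Conditions~\ref{cnd}. Let $\varphi\ge\varphi_0$ be continuous on $[-1,1]$, and let $K_\epsilon$ be convex bodies with radial functions $1+\epsilon\varphi(\theta_1)+o(\epsilon)$, uniformly in $\theta$. Then, as $\epsilon\downarrow0$,
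\[
\delta(K_\epsilon)\le\delta(B)\Bigl(1-d\bigl(\av{t^m}-\av{\varphi}\bigr)\epsilon+o(\epsilon)\Bigr).
\]
\end{theorem}

\begin{proof}
Periodic packings come arbitrarily close to the optimal density. For each $\epsilon$, choose a periodic packing of copies of $\frac r2K_\epsilon$ with density at least $\delta(K_\epsilon)-\epsilon^2$. Write its members as $x+\frac r2O_xK_\epsilon$, where $x\in X$ and $O_x$ is orthogonal, and let $v_x=O_x(1,0,\dots,0)$. Since $\operatorname{vol}(\frac r2B)=\delta(B)$, the density equals $\nu\,\delta(B)(1+d\av\varphi\epsilon+o(\epsilon))$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\nu\le1-d\av{t^m}\epsilon+o(\epsilon).
\end{equation}
By packing circumscribed balls we know that $\nu\ge1-O(\epsilon)$. All error terms below are uniform in the packing and in its points.

\medskip
\noindent\emph{The linearized problem.}
For a pair $b=\{x,y\}$ in $X$, let $\theta_b$ be a unit vector along $x-y$, and define $s_b$ by $|x-y|=r(1+\epsilon s_b/2)$. The radii of the two bodies along the segment $xy$ add up to at most its length. Since $\varphi\ge\varphi_0$ and $\varphi_0$ is even, this gives the constraint
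\begin{equation}\label{eq:constraint}
s_b\ge g_b-o(1),\qquad\text{where }g_b=\varphi_0(v_x\cdot\theta_b)+\varphi_0(v_y\cdot\theta_b)\ge0 .
\end{equation}
Call $b$ \emph{tight} if $s_b\le\epsilon^{-1/3}$. Each point lies in boundedly many tight pairs. By \eqref{eq:slope}, a tight pair has $F(|x-y|)=-\frac{d}{2N}\epsilon s_b+O(\epsilon^{4/3})$, and every other pair has $F(|x-y|)\le0$. So \eqref{eq:CE} gives
\[
\nu-1\le-\frac{d\epsilon}{Nn}\sum_{b\text{ tight}}s_b+o(\epsilon),
\]
and \eqref{eq:goal} will follow from
\begin{equation}\label{eq:lp}
\sum_{b\text{ tight}}s_b\ge nN\av{t^m}-o(n).
\end{equation}

\medskip
\noindent\emph{Regular points.}
By Lemma~\ref{lem:rigid}, there is a finite rigid set $W$ containing $\{0\}\cup\Delta$ and the support of $\sigma$. Fix $R>2\sqrt3\,r+2$ with $W\subset RB$. By Lemma~\ref{lem:charts}, we can let $\eta=\eta(\epsilon)$ tend to zero so slowly that all but $o(n)$ points have an $(R,\eta)$-chart. Call such a point $x$ \emph{marked} if $|v_x\cdot\theta_b|\ge\tau$ for some pair $b=\{x,\iota_x(e')\}$ with $e'\in\Delta$, where $\iota_x$ is a chart at $x$. We choose the charts periodically. At marked points we use (L1) to choose them so that $e'=e$.

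Call $x$ \emph{regular} if it has a chart and $\iota_x$ takes every bond in $W$ to a tight pair. We claim that all but $o(n)$ points are regular. The sum of $F$ over all pairs is at least $-O(\epsilon n)$ by \eqref{eq:CE}, and its positive terms total $O(\epsilon n)$ by \eqref{eq:constraint}. Since $F'(r)<0$, a pair that is not tight but has distance at most $r+2\eta$ contributes at most $-c\epsilon^{2/3}$, for some constant $c>0$. There are thus $O(\epsilon^{1/3}n)$ such pairs. Each lies in $\iota_x(W)$ for boundedly many $x$, which proves the claim.

Let $Y$ be the set of regular marked points, and $|Y|$ their number per period. Distinct lines spanned by vectors of $\Delta$ meet at angles of at least $60^\circ$, whereas $\arccos\tau<30^\circ$. So at a regular point $x$, at most two of the $N$ pairs $b=\{x,\iota_x(e')\}$ have $|v_x\cdot\theta_b|\ge\tau$, and none does unless $x\in Y$. We apply \eqref{eq:design} at the regular points, and $\varphi_0\ge0$ elsewhere, to get
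\begin{equation}\label{eq:uniform}
\sum_{b\text{ tight}}g_b\ge nN\av{t^m}-2\beta|Y|-o(n).
\end{equation}

\medskip
\noindent\emph{The auxiliary objectives.}
For $x\in Y$, transport $\sigma$ by $\iota_x$ to a function $\sigma^x$ on the tight pairs, extended by zero. Lemma~\ref{lem:second}, with $\zeta=O(\epsilon^{2/3})$, shows that the corresponding combination of constraint functions is negligible:
\begin{equation}\label{eq:negligible}
\sum_b\sigma^x_bs_b=O(\epsilon^{1/3}).
\end{equation}
On the other hand,
\begin{equation}\label{eq:gain}
\sum_b\sigma^x_bg_b\ge\kappa-o(1).
\end{equation}
To see this, note that each of the two pairs $\{x,\iota_x(\pm e)\}$ contributes at least $\tau^m-\beta-o(1)$, and the other pairs with $\sigma^x_b>0$ contribute nonnegatively. At any point $y$, the pairs with $\sigma^x_b<0$ use at most one direction from each antipodal pair of $\Delta$, up to a common orthogonal map and an error $o(1)$. By \eqref{eq:design} and $\varphi_0\le t^m$, the sum of $\varphi_0(v_y\cdot\theta_b)$ over these pairs is at most $\frac12N\av{t^m}+o(1)$, whatever $v_y$ may be. There are at most $q$ such points $y$, and \eqref{eq:gain} follows.

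\medskip
\noindent\emph{The multipliers.}
For a tight pair $b$, put
\[
\mu_b=1+\frac1{wM}\sum_{x\in Y}\sigma^x_b ,
\]
where this sum runs over $Y$ in the whole of $\R^d$. The multipliers $\mu_b$ are periodic and uniformly bounded. They are also nonnegative. Indeed, if $\sigma^x_b<0$ and $y\in b$, then $|x-y|\le\sqrt3\,r+\eta$. For fixed $b$ and $y$, all such points $x$ lie in the chart of any one of them. In that chart they correspond to lattice points within $\sqrt3\,r+3\eta$ of the preimage of $y$, and for small $\eta$ there are at most $M$ of these.

Using first \eqref{eq:negligible}, then \eqref{eq:constraint} with $\mu_b\ge0$, and then \eqref{eq:uniform} and \eqref{eq:gain}, we obtain
\begin{align*}
\sum_{b\text{ tight}}s_b
&\ge\sum_{b\text{ tight}}\mu_bs_b-o(n)
\ \ge\sum_{b\text{ tight}}\mu_bg_b-o(n)\\
&\ge nN\av{t^m}+\Bigl(\frac{\kappa}{wM}-2\beta\Bigr)|Y|-o(n).
\end{align*}
The coefficient of $|Y|$ is nonnegative by the last of Conditions~\ref{cnd}. This proves \eqref{eq:lp}.
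\end{proof}

\section{Calculations}

\subsection{A self-stress around an axis}\label{sec:stress}

The same construction works for both lattices. In this subsection we rescale $\Lambda$ so that $r=1$. Fix $e\in\Delta$, and define two subsets of $e^\perp$:
\[
G=\{g\in e^\perp:g+\tfrac12e\in\Delta\},\qquad S=\Delta\cap e^\perp .
\]
Both are centrally symmetric, and $|g|^2=\frac34$ for $g\in G$. After normalization, $G$ is a well-known spherical code with $56$ points in $\R^7$ or $4600$ points in $\R^{23}$ \cite{DGS77}, \cite[Chapter 14]{CS99}. It is an $(m-1)$-design, and its cosines lie in $\{0,\pm\frac13,\pm1\}$. Each point $g$ has $k=27$ or $891$ \emph{neighbors} $g'$ at cosine $\frac13$, that is, with $g\cdot g'=\frac14$.

Call $g\in G$ and $h\in S$ \emph{neighbors} if $g\cdot h=\frac12$. We write $\sim$ for both neighbor relations.

\begin{lemma}\label{lem:sums}
Each $g\in G$ has $k$ neighbors in $S$, and each $h\in S$ has $\ell=k|G|/|S|$ neighbors in $G$. Moreover,
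\[
\sum_{g'\in G,\,g'\sim g}(g'-g)=-\tfrac23kg,\qquad
\sum_{h\in S,\,h\sim g}(h-g)=-\tfrac13kg,\qquad
\sum_{g\in G,\,g\sim h}(g-h)=-\tfrac12\ell h .
\]
\end{lemma}

\begin{proof}
On $G$, the indicator of $g'\sim g$ is a polynomial of degree $4$ in $g\cdot g'$. Since $G$ is a $5$-design, $\sum_{g'\sim g}g'$ is parallel to $g$. Taking the inner product with $g$ shows that it equals $kg/3$, which is the first formula.

The map $g'\mapsto g-g'$ is a bijection from the neighbors of $g$ in $G$ to its neighbors in $S$. This gives their number and the second formula.

The number of neighbors of $h$ is independent of $h$ by (L1), so it equals $\ell$ by double counting. These neighbors are permuted by $g\mapsto h-g$, so their mean is $h/2$.
\end{proof}

Consider the seven layers of lattice points
\[
G_j=G+\tfrac j2e\quad(j=\pm1,\pm3),\qquad S_j=S+\tfrac j2e\quad(j=0,\pm2).
\]
Two points in one layer $G_j$, or in consecutive layers, form a bond exactly when their projections to $e^\perp$ are neighbors. Put
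\[
w=\frac2{k|G|},\qquad q=4|G|+3|S|,
\]
and define $\sigma$ by Table~\ref{tab:stress}. The large stress on the two axial bonds spreads out through $G_{\pm3}$, and is balanced by a small opposite stress on many bonds around the axis.

\begin{table}[ht]
\centering
\begin{tabular}{lc}
bonds & $\sigma$\\ \hline
from $0$ to $\pm e$ & $1$\\
from $e$ to $G_3$, and from $-e$ to $G_{-3}$ & $kw$\\
from $\frac j2e$ to $S_j$, for $j=0,\pm2$ & $\ell w$\\
within $G_1$, and within $G_{-1}$ & $w$\\
within $G_3$, and within $G_{-3}$ & $-w$\\
between $G_i$ and $S_j$, for $|i-j|=1$ & $-w$\\
all others & $0$
\end{tabular}
\caption{The self-stress.}\label{tab:stress}
\end{table}

\begin{lemma}\label{lem:stress}
The function $\sigma$ is a self-stress and satisfies the first three of Conditions~\ref{cnd}.
\end{lemma}

\begin{proof}
We evaluate $\sum_y\sigma_{xy}(y-x)$ using Lemma~\ref{lem:sums}. By central symmetry it vanishes at $x=0$, and it is enough to check the following points:
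\begin{align*}
x&=e: & &-e+kw|G|\,\tfrac12e+\ell w\textstyle\sum_{h\in S}h=0,\\
x&=g+\tfrac32e: & &kw\bigl(-g-\tfrac12e\bigr)-w\bigl(-\tfrac13kg-\tfrac12ke\bigr)-w\bigl(-\tfrac23kg\bigr)=0,\\
x&=g+\tfrac12e: & &-2w\bigl(-\tfrac13kg\bigr)+w\bigl(-\tfrac23kg\bigr)=0,\\
x&=h+\tfrac j2e: & &-2w\bigl(-\tfrac12\ell h\bigr)+\ell w(-h)=0 .
\end{align*}
In the last two lines, the components along $e$ from the layers above and below cancel.

The negative bonds have their endpoints in the seven layers. These contain $q$ points, each of squared length at most $\frac34+\frac94=3$. Finally, let a negative bond lead from a point with projection $p\in e^\perp$ to a point with projection $p'$. Then $p\cdot p'\le\frac12<|p|^2$, so the bond vector has negative inner product with $p$. Two such vectors cannot be opposite.
\end{proof}

\subsection{The $E_8$ lattice}

From now on $\tau=0.97$ and $\beta=10^{-5}$. For $E_8$ we have $|G|=56$, $|S|=126$ and $k=27$. Hence $w=1/756$ and $q=602$. By \eqref{eq:moment}, $\frac12N\av{t^6}=15/8$. Therefore
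\[
\kappa=2(0.97^6-10^{-5})-\frac{602}{756}\cdot\frac{15}8>1.665-1.494>0.17 .
\]
Since $wM=9121/756<13$, we have $2\beta wM<0.001<\kappa$, and Conditions~\ref{cnd} hold.

\subsection{The Leech lattice}

Here $|G|=4600$, $|S|=93150$ and $k=891$. Hence $w=1/2049300$ and $q=297850$. By \eqref{eq:moment}, $\frac12N\av{t^{10}}=2835/512$. Therefore
\[
\kappa=2(0.97^{10}-10^{-5})-\frac{297850}{2049300}\cdot\frac{2835}{512}>1.474-0.805>0.66 .
\]
Since $wM<4\cdot10^{10}/2049300<20000$, we have $2\beta wM<0.4<\kappa$, and Conditions~\ref{cnd} hold again.

\subsection{Bodies that pack worse than the ball}

Theorem~\ref{thm:criterion} now applies in both dimensions and gives the following.

\begin{theorem}\label{thm:general}
Let $(d,m)=(8,6)$ or $(24,10)$. Let $\varphi$ be continuous on $[-1,1]$, with
\[
\varphi(t)\ge t^m-10^{-5}\,\mathbf 1_{\{|t|\ge0.97\}} .
\]
If the convex bodies $K_\epsilon\subset\R^d$ have radial functions $1+\epsilon\varphi(\theta_1)+o(\epsilon)$, uniformly in $\theta$, then
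\[
\limsup_{\epsilon\downarrow0}\frac{\delta(K_\epsilon)-\delta(B)}{\epsilon}\le-d\,\delta(B)\bigl(\av{t^m}-\av\varphi\bigr).
\]
\end{theorem}

\begin{proof}[Proof of the theorem in the introduction]
Let $p=4000$. The second derivative of $\beta t^p-t^m$ is bounded below on $\R$. So for small $\epsilon$ the function $|x|^2+\epsilon(\beta x_1^p-x_1^m)$ is even and uniformly convex, and $K_\epsilon$ is a centrally symmetric convex body. Its radial function is $1+\frac\epsilon2(\theta_1^m-\beta\theta_1^p)+O(\epsilon^2)$.

Dilation by $1+\frac\epsilon2\beta\tau^p$ leaves $\delta$ unchanged, and turns the radial function into $1+\frac\epsilon2\varphi(\theta_1)+O(\epsilon^2)$, where
\[
\varphi(t)=t^m-\beta(t^p-\tau^p)\ge\varphi_0(t).
\]
By Theorem~\ref{thm:general}, it remains to check that $\av{t^p}>\tau^p$. From \eqref{eq:moment},
\[
\av{t^p}=\frac{1\cdot3\cdots(p-1)}{2\cdot4\cdots p}\prod_{j=1}^{d/2-1}\frac{2j}{p+2j}\ge p^{-d/2}\ge4000^{-12}>\exp(-100),
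\]
whereas $\tau^p=0.97^{4000}<\exp(-120)$.
\end{proof}

If $K\subset K'\subset(1+t)K$, then $\delta(K)$ and $\delta(K')$ differ by a factor of at most $(1+t)^d$. So no body at distance $\epsilon$ from the ball can lose more than a constant multiple of $\epsilon$ in density. It also follows that the bodies with $\delta(K)<\delta(B)$ form an open set. In dimensions 8 and 24 this set therefore contains centrally symmetric polytopes arbitrarily close to the ball. We have not determined the infimum of $\delta$ in either dimension.

\begin{thebibliography}{CKMRV17}

\bibitem[BK91]{BK91}
A. Bezdek and W. Kuperberg.
Packing Euclidean space with congruent cylinders and with congruent ellipsoids.
In \emph{Applied Geometry and Discrete Mathematics}, DIMACS Series 4, pages 71--80. AMS, 1991.

\bibitem[BRR24]{BRR24}
K. J. B\"or\"oczky, D. Radchenko, and J. P. G. Ramos.
A quantitative stability result for the sphere packing problem in dimensions 8 and 24.
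\emph{J. Reine Angew. Math.}, 808, 2024.

\bibitem[CE03]{CE03}
H. Cohn and N. Elkies.
New upper bounds on sphere packings I.
\emph{Ann. of Math.}, 157:689--714, 2003.

\bibitem[CJKT11]{CJKT11}
H. Cohn, Y. Jiao, A. Kumar, and S. Torquato.
Rigidity of spherical codes.
\emph{Geom. Topol.}, 15:2235--2273, 2011.

\bibitem[CKMRV17]{CKMRV17}
H. Cohn, A. Kumar, S. D. Miller, D. Radchenko, and M. Viazovska.
The sphere packing problem in dimension 24.
\emph{Ann. of Math.}, 185:1017--1033, 2017.

\bibitem[CM16]{CM16}
H. Cohn and S. D. Miller.
Some properties of optimal functions for sphere packing in dimensions 8 and 24.
arXiv:1603.04759, 2016.

\bibitem[Con88]{Con88}
R. Connelly.
Rigid circle and sphere packings. Part I: Finite packings.
\emph{Structural Topology}, 14:43--60, 1988.

\bibitem[CS99]{CS99}
J. H. Conway and N. J. A. Sloane.
\emph{Sphere Packings, Lattices and Groups}. Third edition, Springer, 1999.

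\bibitem[DGS77]{DGS77}
P. Delsarte, J. M. Goethals, and J. J. Seidel.
Spherical codes and designs.
\emph{Geom. Dedicata}, 6:363--388, 1977.

\bibitem[FT50]{FT50}
L. Fejes T\'oth.
Some packing and covering theorems.
\emph{Acta Sci. Math. (Szeged)}, 12(A):62--67, 1950.

\bibitem[Gar95]{Gar95}
M. Gardner.
\emph{New Mathematical Diversions}. Revised edition, MAA, 1995.

\bibitem[Hal05]{Hal05}
T. C. Hales.
A proof of the Kepler conjecture.
\emph{Ann. of Math.}, 162:1065--1185, 2005.

\bibitem[Kal14]{Kal14}
Y. Kallus.
The 3-ball is a local pessimum for packing.
\emph{Adv. Math.}, 264:355--370, 2014.

\bibitem[Kal15]{Kal15}
Y. Kallus.
Pessimal packing shapes.
\emph{Geom. Topol.}, 19:343--363, 2015.

\bibitem[KK16]{KK16}
Y. Kallus and W. Kusner.
The local optimality of the double lattice packing.
\emph{Discrete Comput. Geom.}, 56:449--471, 2016. arXiv:1509.02241.

\bibitem[Rei34]{Rei34}
K. Reinhardt.
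\"Uber die dichteste gitterf\"ormige Lagerung kongruenter Bereiche in der Ebene und eine besondere Art konvexer Kurven.
\emph{Abh. Math. Sem. Univ. Hamburg}, 10:216--230, 1934.

\bibitem[Via17]{Via17}
M. Viazovska.
The sphere packing problem in dimension 8.
\emph{Ann. of Math.}, 185:991--1015, 2017.

\bibitem[Xue26]{Xue26}
F. Xue.
A proof of the Reinhardt conjecture.
arXiv:2611.21470, 2026.

\end{thebibliography}
\end{document}
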